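# Smale's 17th problem over the reals: square systems in polynomial time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized algorithm that, with probability tending to one, finds a real zero of $n$ random homogeneous polynomials in $n+1$ variables. It runs in time polynomial in the input size $N$, whatever the degrees. For degrees below $(n+1)^2$ the time is $N^{1+o(1)}$. In that range, polynomial time was previously known only with order $\sqrt{n\log n}$ spare variables.

## 1. The problem and the result

Let $F_1,\dots,F_n$ be independent centred Gaussian homogeneous polynomials on $\mathbb R^{n+1}$ with
$$\mathbb E F_i(x)F_i(y)=\langle x,y\rangle^{p_i},\qquad p_i\ge2 .$$
This is the real Kostlan–Shub–Smale model. Put $p=\max p_i$, and let $N=\sum_i\binom{n+p_i}{n}$ be the number of coefficients.

A unit vector is an *approximate zero* if projective Newton's method started there converges immediately and quadratically to a real zero. Cost is counted in the Blum–Shub–Smale model with square roots. Algorithms may draw standard Gaussians.

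Smale's 17th problem [Sm] asks for a polynomial-time algorithm that finds an approximate zero of a random complex system. Smale also raised the real problem and called it more difficult. The best previous results are these.

- Over $\mathbb C$ the problem was solved by Beltrán–Pardo [BP], Bürgisser–Cucker [BC] and Lairez [L1]. Lairez [L2] reached cost $N^{1+o(1)}$. These homotopy methods do not apply over $\mathbb R$, where zeros collide and disappear.
- Real zeros exist with probability $1-O(n^{-1/2})$, by Subag [S2], following Wschebor [W] for equal degrees.
- Montanari and Subag [MS1, Theorem 1] solve the real square problem in polynomial time when $p\ge(n+1)^2$. There $N$ is large enough to pay for a grid search. For smaller degrees they solve $d-O(\sqrt{d\log d})$ equations in $d$ variables.
- For $\alpha d$ equations in $d$ variables, they determine the residual attainable by Lipschitz algorithms to leading order [MS2, MS3].

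The square problem with $p<(n+1)^2$ remained open. To my knowledge, no subexponential algorithm was known even for quadrics.

**Theorem 1.** *There are a randomized algorithm, a constant $C$ and a sequence $\varepsilon_n\to0$ such that, for all $n$ and all $p_1,\dots,p_n\ge2$:*

1. *The algorithm halts within $N^C$ operations. With probability at least $1-\varepsilon_n$ it outputs an approximate zero of $F$.*
2. *If $p<(n+1)^2$, it halts within $CN^{1+\varepsilon_n}$ operations, and every point it outputs is certified to be an approximate zero.*

For $p\ge(n+1)^2$ this follows from [MS1] and [S2]. We prove the rest, so assume $p<(n+1)^2$ from now on.

As in [MS1], the guarantee holds with high probability. I do not claim a deterministic algorithm, or polynomial expected time for an algorithm that must decide every input.

**Outline.** We take mutually orthogonal Gauss–Newton steps, so that each step meets fresh randomness. We show that the step length can shrink by a constant factor each time. Hence $O(\log n)$ steps nearly solve the system. Each step uses up one variable, so a few equations must be left to chance and the run repeated. This takes quasi-polynomial time in $n$, which is already $N^{o(1)}$ when $p>\log^4n$ (Sections 3–6).

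For smaller degrees we recover almost all the used variables. In suitable weighted norms, $F$ is steep and nearly linear along the early steps. Only $(\log n)^{3/4}$ equations are then left to chance, and the chance is $n^{-o(1)}$ (Sections 7–9).

Orthogonal steps come from Subag [S1] and Montanari [M]. Descent along the flat directions of the Jacobian comes from [MS1, MS2]. The conditioning is in the spirit of Bolthausen [B], and the singular value bounds use the method of [SST].

## 2. Tools

Write $l=\log n$. The letters $c,C$ denote absolute constants, and $P_V$ is orthogonal projection onto $V$. "Whp" means with probability $1-o(1)$, uniformly in the degrees. We ignore rounding. Union bounds over $l^{O(1)}$ events of probability $l^{-\omega(1)}$ are left implicit.

We use four known facts.

**(G1)** Let $g$ be standard Gaussian and $0\preceq Q\preceq I$. Then $\frac12\operatorname{tr}Q-k\le g^TQg\le2\operatorname{tr}Q+k$, except with probability $2e^{-ck}$. By Anderson's inequality, the lower bound survives adding an independent vector to $g$.

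**(G2)** If each of the $k$ rows of a matrix is at distance at least $\tau$ from the span of the others, then $\sigma_{\min}\ge\tau/\sqrt k$. For a $k\times k'$ matrix equal to a fixed matrix plus $\sigma$ times a standard Gaussian one, (G1) shows that each distance is at least $c\sigma\sqrt{k'-k}$, except with probability $2e^{-c(k'-k)}$.

**(G3)** (Chevet's inequality and Gaussian concentration.) Let $G$ be a centred Gaussian tensor of order at most 3 with covariance $\preceq I$. For fixed matrices $M_a$, with probability at least $1-1/n$,
$$\sup_{|v_a|\le1}G[M_1v_1,M_2v_2,\dots]\le C\sqrt l\,\sum_a\|M_a\|_{HS}\prod_{b\ne a}\|M_b\|.$$

**(G4)** [MS1, Lemma 2.1] Whp $\|D^kF(x)\|\le Cp^k\sqrt{n\log p}$ for all $k\le4$ and $|x|\le1$. By homogeneity this extends to $|x|\le1+1/p$.

**Newton's method.** We use Kantorovich's theorem, valid in any norms. Suppose $\|DF(x)^{-1}\|\le\mu$, that $\|D^2F\|\le M$ within distance $2\mu\|F(x)\|$ of $x$, and that $\mu^2M\|F(x)\|\le1/4$. Then Newton's method converges quadratically to a zero at which $\|DF^{-1}\|\le2\mu$.

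To each candidate point the algorithm applies $\log N$ Newton steps in an affine chart. It then normalizes the result $x$ and outputs it if
$$p^2\|F\|\,\|(DF(x)|_{x^\perp})^{-1}\|_{HS}^2\,|F(x)|\le c ,$$
where $\|F\|$ is the Bombieri norm. By Shub and Smale's $\alpha$-theory and higher derivative estimate [BCSS, Chapters 8 and 14], this certifies an approximate zero. Whp $\|F\|\le2\sqrt N$. So the test is passed whenever Kantorovich's theorem applies with constants polynomial in $n$.

**Ridge matrices.** Put $Q_\eta(M)=\eta^2(MM^T+\eta^2)^{-1}$. Then
$$y^TQ_\eta(M)y=\min_v\ \eta^2|v|^2+|y-Mv|^2, \tag{1}$$
and the minimizer satisfies $y-Mv=Q_\eta(M)y$. For a unit vector $y$, put $a=M^Ty$ and $M_y=(I-yy^T)M$. The Schur complement formula gives
$$y^TQ_\eta(M)y=\big(1+\eta^{-2}a^TQ_\eta(M_y^T)a\big)^{-1}. \tag{2}$$
Deleting a column of $M$ increases $Q_\eta(M)$, and increases its trace by at most 1. Deleting a row does not increase the trace.

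**Lemma 2.** *Let $A$ be $n\times(n+1)$ with independent centred Gaussian entries, of variance $\sigma_i^2$ in row $i$. Put $\Theta=\sum\sigma_i^{-2}$. There is an absolute $c_0\in(0,1)$ such that, with probability $1-O(1/n)$, for all $k\ge l^{9/8}$ and $\eta=k/\sqrt\Theta$:*

*(a) $\operatorname{tr}Q_\eta(A)\le8k$.*

*(b) If $k\le\Theta\min\sigma_i^2$, then at least $c_0k$ singular values of $A$ are at most $\eta$.*

*Proof.* Let $\phi(k)$ be the trace, and first let $k\in[l^{1.1},n]$ be a power of two. By (2) and (G1), the diagonal entries of $Q_\eta(A)$ are $(1+\sigma_i^2\Theta k^{-2}\chi_i)^{-1}$, where $\phi/2-k\le\chi_i\le2\phi+4+k$.

If $\phi\ge4k$, then $\chi_i\ge k$, and summing gives $\phi\le k$, a contradiction. If $\phi\le k\le\Theta\min\sigma_i^2$, then $\chi_i\le4k$, and summing gives $\phi\ge k/5$. Monotonicity yields (a), and $\phi(k)\ge k/10$ in the range of (b).

By (a), at most $16k'$ singular values lie below $k'/\sqrt\Theta$. So, for fixed small $\epsilon$, those above $k/\sqrt\Theta$ contribute at most $C\epsilon^2k$ to $\phi(\epsilon k)\ge\epsilon k/10$. This proves (b). ∎

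## 3. Orthogonal steps

The algorithm chooses orthonormal vectors $e_0,e_1,\dots$. Put $S_t=\operatorname{span}(e_0,\dots,e_t)$. The choice of $e_{t+1}$ uses the algorithm's coins and the values of $F$ and $DF$ on $S_t$. For a coordinate vector $a$, let $a_{<j}$ and $a_{\le j}$ denote its truncations.

**Lemma 3.** *There are independent centred Gaussian fields $\mathcal A(a)\in\mathbb R^{n\times(n+1)}$ and $\Psi_j(a)\in\mathbb R^n$, with independent entries and independent of the coins, with the following properties.*

*In row $i$, the entries of $\mathcal A$ have covariance $p_i\langle a,a'\rangle^{p_i-1}$. The entry of $\Psi_j$ has covariance*
$$(q+b)^{p_i}-q^{p_i}-p_iq^{p_i-1}b,\qquad q=\langle a_{<j},a'_{<j}\rangle,\quad b=a_ja_j' .$$
*For $x=\sum_{j\le t}a_je_j$ and $w\perp S_t$,*
$$F(x)=\sum_{j\le t}\big[a_j\mathcal A(a_{<j})e_j+\Psi_j(a)\big],\qquad DF(x)w=\mathcal A(a_{\le t})w. \tag{3}$$
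*Let $\mathcal F_t$ be generated by the coins, $\Psi_0,\dots,\Psi_t$ and all $\mathcal A(a_{\le t})$. Given $\mathcal F_t$, the "unexplored" part of $F$, consisting of the monomials of degree at least 2 in $S_t^\perp$, has its unconditional law.*

*Proof.* Use induction on $t$. Given $\mathcal F_{t-1}$, the vector $e_t$ is fixed. Split the unexplored part by its degree in $w\in S_t^\perp$. This gives three independent pieces.

The piece of degree 0 is $\Psi_t$, and the piece of degree at least 2 remains unexplored. The piece of degree 1 has covariance $p_i[(q+b)^{p_i-1}-q^{p_i-1}]\langle w,w'\rangle$. Complete it to a matrix field by adding independent auxiliary columns on $S_t$, and call the result $\mathcal A(a_{\le t})-\mathcal A(a_{<t})$. The conditional laws of the new fields do not depend on $\mathcal F_{t-1}$. ∎

The proof allows any $\mathcal F_t$-measurable choice of $e_{t+1}$. In particular, the algorithm may draw and use the auxiliary columns along its path. We do not count them as coins.

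The path is $x_t=\sum_{j\le t}\rho_je_j$ with deterministic $\rho_j>0$. Put $r_0=1/2$ and $r_t=\rho_t/|x_{t-1}|$. The $r_t$ will be nonincreasing. Define
$$\sigma_{t,i}^2=\max\Big(\frac1{p_i-1},r_t^2\Big),\qquad W_t=\operatorname{diag}\big(\sigma_{t,i}\,p_i^{-1/2}|x_t|^{-p_i}\big),$$
$$f_t=W_tF(x_t),\qquad A_t=|x_t|W_t\mathcal A(\rho_{\le t}),\qquad w_t=r_te_t .$$
Whatever the algorithm does, $A_t$ has independent Gaussian entries of variance $\sigma_{t,i}^2$. With $\Delta_t=W_tW_{t-1}^{-1}\preceq I$, formula (3) gives
$$f_t=\Delta_t(f_{t-1}+A_{t-1}w_t)+\xi_t,\qquad A_t=\sqrt{1+r_t^2}\,\Delta_tA_{t-1}+G_t, \tag{4}$$
starting from $f_0=\xi_0$ and $A_0=G_0$.

The noises $\xi_t,G_t$ are independent of each other and of the past. For $t\ge1$ their variances in row $i$ are respectively
$$\frac{\sigma_{t,i}^2}{p_i}\,\mathbb P\Big(\mathrm{Bin}\big(p_i,\tfrac{r_t^2}{1+r_t^2}\big)\ge2\Big)\quad\text{and}\quad\sigma_{t,i}^2\big(1-(1+r_t^2)^{1-p_i}\big).$$
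For all $t\ge0$ the variances lie in $[cr_t^4/p^2,\,8r_t^4]$ and $[r_t^2/2,\,4r_t^2]$ respectively.

The *effective dimension* at time $t$ is
$$d_t=r_t^2\sum_i\sigma_{t,i}^{-2}=\sum_i\min\big(1,(p_i-1)r_t^2\big)\in[nr_t^2,\ npr_t^2].$$

## 4. Descent

**Lemma 4.** *There are absolute constants $\epsilon_0,\beta,c_1>0$ with the following property. Let $M$ be a fixed matrix plus a matrix of i.i.d. centred Gaussian columns with covariance $\succeq r^2I/4$. Let $\xi$ be an independent centred Gaussian vector with covariance $\preceq20r^4I$. Suppose*
$$3\le k\le\Phi,\qquad\eta=r\sqrt\Phi,\qquad b\ge\beta r^2\Phi/\sqrt k,\qquad r/2\le r'\le r,$$
*and let $h$ be fixed with $|h|\le b$.*

*Let $\mathcal E$ be the event that $\operatorname{tr}Q_\eta(M)\le\epsilon_0\Phi$ and $\|M|_U\|\le\eta$ for some $k$-dimensional subspace $U$. On $\mathcal E$, except with probability $Ce^{-ck}$,*
$$\min_{|w|=r'}|h+\xi+Mw|\le b-c_1r^2\sqrt k .$$

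*Proof.* We build $w$ from three pieces.

*Reducing $h$.* If $h=0$, take $u=0$. Otherwise let $y=h/|h|$, and let $U'$ be spanned by the $k$ bottom right singular vectors of $M_y$. On $\mathcal E$ we have $\|M_y|_{U'}\|\le\eta$. The row $M^Ty$ has an isotropic Gaussian component of variance $r^2/4$ independent of $M_y$. By (G1), $|P_{U'}M^Ty|\ge cr\sqrt k$.

Let $u$ be a suitable negative multiple of $P_{U'}M^Ty$ with $|u|\le r/4$. Then, with $g=cr^2\sqrt k$,
$$|h+Mu|^2\le(|h|-g)_+^2+r^4\Phi\le b^2-bg+r^4\Phi .$$
Here $\beta$ is chosen so that $g\le b$ and $bg\ge12r^4\Phi$. In particular $|h+Mu|\le b$.

*Removing the noise.* Put $Q=Q_\eta(M)$. For small $\epsilon_0$, (G1) gives $\xi^TQ\xi\le r^4\Phi/16$. By (1) there is $v$ with $|v|\le r/4$ and $\xi+Mv=Q\xi$, and $|Q\xi|^2\le r^4\Phi$. Given $M$, the cross term $2\langle h+Mu,Q\xi\rangle$ is Gaussian with standard deviation at most $Cr^2b$. So it is at most $bg/2$, except with probability $e^{-ck}$.

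*Padding.* Add a vector of $U$, orthogonal to $u+v$ and to $M^T(h+Mu+Q\xi)$, to bring the length to $r'$. This adds at most $r^4\Phi$ to the squared residual.

The squared residual is now at most $b^2-bg/2+3r^4\Phi\le(b-g/8)^2$. ∎

Let $\Pi$ be an orthogonal projection of $\mathbb R^n$ commuting with $\Delta_t$, and let $V_t\subset S_t^\perp$. Assume both are determined before the noises at time $t$. A **descent step** chooses $w_{t+1}\in V_t$ of length $r_{t+1}$ to minimize the norm of
$$h_{t+1}=\Pi(f_t+A_tw_{t+1}).$$
It uses only $\Pi f_t$ and $\Pi A_t|_{V_t}$. By (4), $\Pi f_t=\Delta_th_t+\Pi\xi_t$, with $h_0=0$.

**The schedule.** Fix parameters $d_*\ge l^{9/8}$ and $k_*\in[\sqrt l,\,c_0d_*/2]$.

- If $d_t\ge d_*$, put $k_t=c_0d_t/2$ and $r_{t+1}=(1-\kappa)r_t$.
- If $d_t<d_*$, put $k_t=k_*$ and $r_{t+1}=(1-\kappa k_*/d_*)r_t$.

Put $\Phi_t=C_1\max(d_t,d_*)$ and $b_t=\beta r_t^2\Phi_t/\sqrt{k_t}$. We will always have
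$$\operatorname{codim}V_t\le\tfrac{c_0}2\max(d_t,d_*),\qquad\dim V_t-\operatorname{rank}\Pi\ge k_*\ \text{ if }d_t<d_*. \tag{5}$$

For a large absolute $C_1$, the event $\mathcal E$ then holds for $M=\Pi A_t|_{V_t}$. Indeed, Lemma 2(a) bounds the trace by $(8\sqrt{C_1}+1)\max(d_t,d_*)$. The subspace $U$ comes from Lemma 2(b) with $k=d_t$ if $d_t\ge d_*$, and from $\ker M$ otherwise.

Since $d_t/r_t^2$ is nondecreasing, a small absolute $\kappa$ gives $b_t-b_{t+1}\le\frac{c_1}4r_t^2\sqrt{k_t}$. Lemma 4 now yields:

**(D)** Over $O(l)$ descent steps, whp each of the bounds $|h_t|\le b_t$ and $|h_t|\le2b_t$ propagates from $t$ to $t+1$, with $\frac{c_1}2r_t^2\sqrt{k_t}$ to spare.

The spare room lets us minimize only to accuracy $n^{-C}$, by approximate diagonalization and one-dimensional root finding. Evaluating $F$ and $DF$ costs $O(N)$, and $n^3\le2N$. So a step costs $Nl^{O(1)}$.

## 5. Solving the last equations by chance

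In the next lemma, $\omega$ is the seed of a run, $\gamma_i$ is the value of an ignored equation at the end of the run, and $m_i$ is its gradient.

**Lemma 5.** *Fix $c_2>0$. Let $q\to\infty$, $K=q^{o(1)}$, $\epsilon\le1/q$ and $K\log(1/\epsilon)\le q$. Let $(\Omega,\nu)$ be a probability space, and let $\Gamma_1,\dots,\Gamma_K$ be independent standard Gaussian vectors. Put*
$$\gamma_i(\omega)=a_i(\omega)+\langle\Gamma_i,z_i(\omega)\rangle,\qquad\text{where }|a_i|\le1,\ |z_i|\le1 .$$
*Let $m_i\in\mathbb R^K$ be a function of $(\omega,\Gamma_i)$. Assume:*

*(i) $\nu(z_i\in\mathcal B)\le e^{-q^2}$ for every ball $\mathcal B$ of radius $c_2$.*

*(ii) $\mathbb P(|\gamma_i|\le\epsilon,\ |\langle m_i,v\rangle|\le\tau)\le\epsilon/q^2$ for every $\omega$ and unit vector $v$.*

*Then whp the set of $\omega$ with $\max|\gamma_i|\le\epsilon$ and $\sigma_{\min}(m_1,\dots,m_K)\ge\tau/\sqrt K$ has measure at least $\epsilon^{2K}/2$.*

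*Proof.* Constants here may depend on $c_2$. We first show that, for a fixed probability measure $\mu\le e^{2q}\nu$,
$$\mathbb P\big[\mu(|\gamma_i|\le\epsilon)<\epsilon/q\big]\le Cq^{-c}. \tag{6}$$
Drop the index $i$. If $\dim U\le q+1$, the points of the unit ball within $c_2/2$ of $U$ are covered by $C^q$ balls of radius $c_2$. Hence
$$\mu(\operatorname{dist}(z,U)\le c_2/2)\le e^{-q^2/2}. \tag{7}$$

Let $U$ be spanned by the top $q$ eigenvectors of $\int zz^Td\mu$, and put $z'=P_{U^\perp}z$. Then $\iint\langle z'(\omega),z'(\tilde\omega)\rangle^2d\mu\,d\mu\le1/q$. Let $t=c\sqrt{\log q}$ with $c$ small. By Markov's inequality, except with probability $Cq^{-c}$, the set
$$\Omega_1=\{|\langle\Gamma,z-z'\rangle|\le t,\ |z'|>c_2/2\}$$
has measure at least $1/2$. Condition on $P_U\Gamma$, and put $\mathcal Z=\mu(\Omega_1\cap\{|\gamma|\le\epsilon\})$. Then $\mathbb E\mathcal Z\ge\epsilon q^{-1/10}$.

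By (7), all pairs in $\Omega_1^2$ outside a set of measure $e^{-q^2/2}$ satisfy $\operatorname{dist}(\tilde z',\mathbb Rz')>c_2/2$. For such a pair, the covariance matrix of $(\gamma,\tilde\gamma)$ has determinant at least $(c_2/2)^4$. This stays true as its off-diagonal entry is moved to 0. Along the way, the joint density has bounded derivative in that entry. So the two indicators have covariance at most $C\epsilon^2|\langle z',\tilde z'\rangle|$.

Thus $\operatorname{Var}\mathcal Z\le C\epsilon^2q^{-1/2}+e^{-q^2/2}$, and Chebyshev's inequality gives (6).

Let $\mathcal L=\{\max|\gamma_j|\le\epsilon\}$, and let $\mathcal L_i$ be the same set without the $i$th constraint. For each $i$, impose the constraints one at a time, with $i$ last, applying (6) to the conditioned measures. Their densities stay below $(q/\epsilon)^K\le e^{2q}$. After these $K^2$ applications, whp
$$\nu(\mathcal L)\ge(\epsilon/q)^K,\qquad\nu(\mathcal L)\ge(\epsilon/q)\,\nu(\mathcal L_i)\quad\text{for all }i.$$

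Consider the part of $\mathcal L$ where $m_i$ is within $\tau$ of the span of the other $m_j$. By (ii), its expected measure given $(\Gamma_j)_{j\ne i}$ is at most $\epsilon q^{-2}\nu(\mathcal L_i)$. By Markov's inequality, whp these $K$ parts cover at most half of $\mathcal L$. Apply (G2) on the rest. ∎

## 6. Proof of Theorem 1 when $p>l^4$

Let $K=l^2$, and let $\Pi$ keep the first $n-K$ equations. Fix a subspace $R$ of dimension $K/2$, and draw $e_0$ uniformly from the unit sphere of $R^\perp$. Take descent steps with $V_t=(S_t+R)^\perp$, $k_*=K/4$ and $d_*=2K/c_0$, until $r_T\le n^{-100}$.

Then $T=O(l)$ and (5) holds. By (D), whp the point $x=x_T/|x_T|$ satisfies $|\Pi F(x)|\le n^{-100}$.

By (G2), whp $\sigma_{\min}(\Pi A_T|_{R^\perp})\ge n^{-2}$. So $\Pi A_T|_{V_T}$ has at most $T+1$ singular values below $n^{-2}$. Let $\mathcal N$ be the span of their left singular vectors. The columns $A_T|_R$ are independent of $\mathcal N$, so (G2) gives $\sigma_{\min}(P_{\mathcal N}A_T|_R)\ge n^{-2}$.

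To solve $\Pi A_Tw=y$, first match the $\mathcal N$-component using $R$, and then match the rest using $V_T$. Since $\|A_T\|\le n$, whp $\Pi DF(x)|_{x^\perp}$ has a right inverse of norm at most $n^6$.

Condition on the first $n-K$ equations. Whp both conclusions hold for at least half of the seeds $e_0$. Let $\nu$ be uniform on those seeds. Apply Lemma 5 with $q=n^{1/3}$, $\epsilon=n^{-100}$ and $\tau=1/n$. Here $\gamma_i$ is the value at $x$ of one of the last $K$ equations, so $a_i=0$ and $z_i$ is a tensor power of $x$. The vector $m_i$ is the gradient of that equation on the kernel of $\Pi DF(x)|_{x^\perp}$.

Condition (ii) holds because the value and the tangential gradient are independent. For (i), note that $\langle x,e_0\rangle\ge c$. If $z_i$ lies in a given ball of small radius $c_2$, then $\pm x$ is within $2c_2$ of a fixed unit vector $x^*$. Hence $|\langle x^*,e_0\rangle|\ge c/2$, which has probability at most $e^{-cn}$.

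For the seeds given by Lemma 5, (G4) yields
$$|F(x)|\le n^{-99},\qquad\|(DF(x)|_{x^\perp})^{-1}\|\le n^{12},\qquad\|D^2F\|\le n^5 .$$
So Kantorovich's theorem applies. Whp such a seed occurs among $\epsilon^{-3K}=e^{O(l^3)}$ independent runs. This number is $N^{o(1)}$, because $N\ge2^{\min(n,p)}$. ∎

## 7. The algorithm when $p\le l^4$

Put
$$\Lambda=e^{(\log l)^2},\quad\mathsf k=e^{(\log l)^3},\quad L=e^{(\log l)^4},\quad K=l^{3/4},\quad k_*=K/4,\quad d_*=l^{9/8}.$$
Write $a\lesssim b$ for $a\le\Lambda^Cb$. This hides powers of $l$ and $p$, while $\Lambda^C=\mathsf k^{o(1)}$. Write $\mathrm{poly}$ for a quantity at most $\mathsf k^C=L^{o(1)}$.

Let $m=O(l)$ be the first time with $d_m\le\Lambda$, and put $r=r_m$. Then $\Lambda/(2np)\le r^2\le\Lambda/n$. Scale the path so that $|x_m|=1$.

Call a subspace *soft* for a matrix if the matrix has norm at most $\theta=\Lambda^{1/4}/\sqrt n$ on it. Note that $\theta\le r\Lambda^{-1/5}$. By Lemma 2, whp each $A_t$ and $A_t^T$ has a soft subspace of dimension $c\Lambda^{1/4}$, which approximate diagonalization finds. So the subspaces requested below exist whp. If one does not, the algorithm stops.

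### Stage I

Take $m$ descent steps with $\Pi=I$, modified in two ways that keep some randomness hidden for later use.

*Blurring.* By (3), the algorithm can compute $\psi_t=\sum_{j\le t}\Psi_j(\rho)$. With standard Gaussian coins $\zeta_t$, put
$$\tilde\psi_t=\psi_t+\Lambda^{-1}r_t^2W_t^{-1}\zeta_t,\qquad\bar\psi_t=\mathbb E[\psi_t\mid\tilde\psi_0,\dots,\tilde\psi_t].$$
This is a scalar Kalman filter in each row. The algorithm uses $\bar f_t=f_t-W_t(\psi_t-\bar\psi_t)$ in place of $f_t$.

The vector $\bar f_t$ obeys (4) with noise $W_t(\bar\psi_t-\bar\psi_{t-1})$. For $t\le m$ we now call this noise $\xi_t$. These innovations are independent of each other and of $\mathcal A$. Their entries are independent Gaussians with variances in $[cr_t^4/p^2,\,9r_t^4]$. The entries of $f_t-\bar f_t$ have standard deviation at most $r_t^2/\Lambda$.

*Dithering.* Let $\upsilon_0,\dots,\upsilon_m$ be independent uniform unit vectors in $\mathbb R^{m+1}$. Below, $U_t$ is a subspace of dimension $m+1$ with orthonormal frame $O_t$.

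Fix $U_0$ and put $e_0=O_0\upsilon_0$. Let $V_t$ be the orthogonal complement of $U_0,\dots,U_t,\hat w_1,\dots,\hat w_t$. Let $\hat w_{t+1}\in V_t$ minimize $|\bar f_t+A_tw|$ subject to $|w|=r_{t+1}/\sqrt2$. Choose $U_{t+1}\subset V_t\cap\hat w_{t+1}^\perp$ soft for $A_t$. These choices use only $\bar f_t$, $A_t$ and $V_t$. Put
$$w_{t+1}=\hat w_{t+1}+r_{t+1}O_{t+1}\upsilon_{t+1}/\sqrt2,\qquad h_{t+1}=\bar f_t+A_tw_{t+1}.$$

Dithering changes $h_{t+1}$ by at most $r_{t+1}\theta$, which the spare room in (D) absorbs. So whp
$$|h_t|\le b_t\lesssim r_t^3\sqrt n\qquad(t\le m). \tag{8}$$

### Splitting the equations

Put $z=x_m$, $S=S_m$ and $A=A_m$. From now on, multiply $F,\mathcal A,\Psi_j,\psi_t,\bar\psi_t$ by $W_m=\operatorname{diag}((p_i(p_i-1))^{-1/2})$, keeping their names. Then $A=\mathcal A(\rho_{\le m})$. For $t\le m$, the objects $F(x_t)$ and $\mathcal A(\rho_{\le t})$ are deterministic diagonal contractions of $f_t$ and $A_t$. Put $J=DF(z)$.

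With $\hat x_t=x_t/|x_t|$, the vectors
$$e_j'=\frac{e_j-r_j\hat x_{j-1}}{\sqrt{1+r_j^2}},\qquad1\le j\le m,$$
form an orthonormal basis of $S\cap z^\perp$. Also $e_j'\perp x_t$ for $t\ge j$. Let $\partial_j$ be the derivative along $e_j'$ in the coordinates $a$. We write each $v\in z^\perp$ as
$$v=s+w,\qquad s=\sum s_je_j',\quad w\in S^\perp,\qquad\text{and put}\quad|s|_*^2=\sum r_j^2s_j^2 .$$

Call $j\in\{1,\dots,m\}$ *old* if $r_j\ge Lr$, and *recent* otherwise. There are $O(\log L)$ recent indices. Let $S_{\rm old}$ be the span of the old $e_j'$. The algorithm makes the following choices.

- $B=J(S_{\rm old})$. These equations will be corrected using the old directions.
- $H_0\subset\mathbb R^n$ is soft for $A^T$, has dimension $l^2$, and is a function of $A$.
- $E\subset H_0$ has dimension $K$ and is orthogonal to $B$ and to $\bar f_m$. These equations are left to chance.
- $\Pi$ is the projection onto $(B+E)^\perp$.
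- $R,U\subset S^\perp$ are orthogonal and soft for $A$, have dimensions $K/2$ and $\Lambda^{1/5}$, and are functions of $(A,S)$.

### Stage II

Freeze the weights: for $t>m$ put $f_t=F(x_t)$, $A_t=\mathcal A(\rho_{\le t})$ and $r_t=\rho_t$. Then (4) holds with both prefactors equal to $I$. All variances change only by factors $1+o(1)$.

Put $r_{m+1}=r$, and draw the *seed* $e_{m+1}$ uniformly from the unit sphere of $U$. Then take descent steps with $\Pi$ and $V_t=(S_t+R)^\perp$, until $r_T\le r/L$. Put $x=x_T$, and solve
$$Js^\circ=-P_BF(x),\qquad s^\circ\in S_{\rm old}.$$
The candidate is $x+s^\circ$, in the chart $z+z^\perp$.

Stage I is run once, and Stage II is run $L^{3K}=n^{o(1)}$ times with independent seeds. The total cost is $N^{1+o(1)}$.

## 8. The geometry at the end of Stage I

Euclidean norms lose powers of $n$ in Kantorovich's theorem, so we use weighted ones. Put $\sigma_*=\mathsf k/\sqrt n$ and $r_*=\sqrt{\mathsf k/n}$. Then $\sqrt{\mathsf k}\lesssim r_*/r\lesssim\sqrt{\mathsf k}$. Define
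$$\|w\|_X^2=\big\langle w,(I+(A^TA)^{1/2}/\sigma_*)w\big\rangle,\qquad\|y\|_Y^2=\mathsf k^{-1}\big\langle y,(I+(AA^T)^{1/2}/\sigma_*)^{-1}y\big\rangle .$$
The singular value decomposition gives
$$|w|\le\|w\|_X,\qquad\|y\|_Y\le\frac{|y|}{\sqrt{\mathsf k}},\qquad\|Aw\|_Y\le r_*\|w\|_X\le2\big(r_*|w|+\|Aw\|_Y\big). \tag{9}$$
If $|Aw|\le\sigma_*|w|$, then $\|w\|_X\le\sqrt2|w|$. If $\lambda$ is a unit vector with $|A^T\lambda|\le\sigma_*$, then $|\langle\lambda,y\rangle|\le\sqrt{2\mathsf k}\|y\|_Y$.

Write $\mathsf Q_k=Q_{k/\sqrt n}(A)$ and $\mathsf Q_k'=Q_{k/\sqrt n}(A^T)$, where $k$ ranges over $\mathsf k,2\mathsf k,4\mathsf k,\dots$ up to $n^2$. With $X^*$ the dual norm,
$$\|y\|_Y^2\le C\sum_kk^{-1}y^T\mathsf Q_ky,\qquad\|w\|_{X^*}^2\le C\mathsf k\sum_kk^{-1}w^T\mathsf Q_k'w. \tag{10}$$
By Lemma 2, the traces of $\mathsf Q_k$ and $\mathsf Q'_k$ are $\lesssim k$, and are $\gtrsim k$ for $k\le n$.

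Call a vector, matrix or 3-tensor *generic* if, conditionally on data that determine $A$, it is centred Gaussian with covariance $\lesssim I$. By (10) and (G3), a generic object has norm $\lesssim1$ in $Y$, in $X\to Y$, or in $X\times X\to Y$ respectively.

### Upper bounds

The first lemma says that the small singular vectors of $A$ are well spread relative to earlier data.

**Lemma 6.** *Let $0\le j\le m$, and let $y,v$ be $\mathcal F_{j-1}$-measurable. Except with probability $O(1/n)$,*
$$|\mathsf Q_k^{1/2}y|\lesssim\sqrt{\frac kn}\frac{|y|}{r_j},\qquad|\mathsf Q_k'^{1/2}v|\lesssim\sqrt{\frac kn}\frac{|v|}{r_j},\qquad|\mathsf Q_k^{1/2}\mathcal A(\rho_{<j})v|\lesssim\Big(\frac k{\sqrt n}+r_j\sqrt k\Big)|v| .$$
*In particular, $\|y\|_Y\lesssim|y|/(r_j\sqrt n)$ and $\|e_j\|_{X^*}\lesssim r_*/r_j$.*

*Proof.* We have $A=\mathcal A(\rho_{<j})+G$, where $G$ is independent of $\mathcal F_{j-1}$ and has entry variances in $[cr_j^2/p,\,Cr_j^2]$.

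The first bound is trivial for $k>n$. For $k\le n$, apply (2). The row $a$ has an independent Gaussian component of variance $\gtrsim r_j^2$. So (G1) makes the quadratic form in (2) $\gtrsim r_j^2k$, which is the claim. The second bound is the same argument for $A^T$.

For the third, (1) gives $|\mathsf Q_k^{1/2}Av|\le k|v|/\sqrt n$. Also $\mathsf Q_k\preceq Q_{k/\sqrt n}(A|_{v^\perp})$. The latter has trace $\lesssim k$ and is conditionally independent of $Gv$, so (G1) applies. The last two claims follow from (10). ∎

**Lemma 7.** *Whp $\|F(z)\|_Y\lesssim r^2$ and $\|Js\|_Y\lesssim|s|_*$ for all $s$. Moreover, at every $x\in z+z^\perp$ with $|x-z|\le r_*$,*
$$\|D^2F(x)[s+w,s'+w']\|_Y\lesssim(|s|+\|w\|_X)(|s'|+\|w'\|_X). \tag{11}$$

*Proof. Step 1.* Let $\Delta$ be any deterministic diagonal matrix of norm $\lesssim1$. By (8) and Lemma 6, $\|\Delta h_j\|_Y\lesssim r_j^2$. The vectors $\Delta\xi_j$ and $\Delta(f_j-\bar f_j)$ are $r_j^2$ times generic vectors. Since $\bar f_j=\Delta_jh_j+\xi_j$ and $A_{j-1}w_j=h_j-\bar f_{j-1}$, we get
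$$\|\Delta f_j\|_Y\lesssim r_j^2,\qquad\|\Delta A_{j-1}e_j\|_Y\lesssim r_j. \tag{12}$$
This includes the bound on $F(z)$.

*Step 2.* We show that
$$\|Ge_j\|_Y\lesssim1\qquad\text{for }G=\partial_{j'}\mathcal A(\rho_{<j}),\quad j'<j. \tag{13}$$
The entries of $G$ have variance at most 1. Since $e_{j'}'\perp x_t$ for $t\ge j'$, the matrix $G$ is uncorrelated with $(A_{j-1},A,\xi_{j-1})$, hence independent of it.

Put $n_j=nr_j^2$ and $\eta=n_j/\sqrt n$. Both $A_{j-1}$ and $\mathcal A(\rho_{<j})$ have $\operatorname{tr}Q_\eta\lesssim n_j$. Indeed, if $pr_j^2\le1$, all their variances are at least $c/p$ and Lemma 2 applies. Otherwise $n\lesssim n_j$.

Let $-w^0$ be the minimizer in (1) for $M=A_{j-1}$ and $y=\xi_{j-1}$. By (G1),
$$\eta|w^0|+|\xi_{j-1}+A_{j-1}w^0|\lesssim r_j^2\sqrt{n_j}=\eta r_j .$$
So $Gw^0$ is $r_j$ times a generic vector. Put $w^1=w_j-w^0$. From $A_{j-1}w_j=h_j-\Delta_{j-1}h_{j-1}-\xi_{j-1}$ and (8), we get $\eta|w^1|+|A_{j-1}w^1|\lesssim\eta r_j$. Equivalently, $w^1=Q_\eta(A_{j-1}^T)^{1/2}b$ with $|b|\lesssim r_j$.

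By (10), it remains to show that $y=Gw^1$ satisfies $|\mathsf Q_k^{1/2}y|\lesssim r_j\sqrt k$. For $k\ge n_j$ this is (G3). For $k<n_j$, (G3) gives $|Q_\eta(\mathcal A(\rho_{<j}))^{1/2}y|\lesssim r_j\sqrt{n_j}$. By (1),
$$y=\mathcal A(\rho_{<j})v+y',\qquad|v|\lesssim1,\quad|y'|\lesssim r_j\sqrt{n_j},$$
where $v$ and $y'$ are $\mathcal F_{j-1}$-measurable. Lemma 6 completes the proof of (13).

*Step 3.* Put $\mathsf P=\operatorname{diag}(p_i)$. Differentiating (3) and using homogeneity gives
$$Je_j'=\frac{(I-r_j^2(\mathsf P-I))\mathcal A(\rho_{<j})e_j-r_j\mathsf PF(x_{j-1})/|x_{j-1}|}{\sqrt{1+r_j^2}}+\sum_{j<t\le m}\rho_t\,\partial_j\mathcal A(\rho_{<t})e_t+\sum_{j\le t\le m}\partial_j\Psi_t(\rho).$$
Since $\Psi_t$ vanishes to second order at $a_t=0$, the vector $\partial_j\Psi_t(\rho)$ is $r_t$ times a generic one. So (12) and (13) give $\|Je_j'\|_Y\lesssim r_j$.

We now bound $D^2F(z)$. On $S^\perp\times S^\perp$ it is generic, by Lemma 3. The mixed part is $\partial_j\mathcal A(\rho_{\le m})$, which is generic because $e_j'\perp z$.

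For $D^2F(z)[e_{j'}',e_j']$ with $j'\le j$, the $\Psi_t$ contribute generic vectors. Consider the term $a_t\mathcal A(a_{<t})e_t$. The $t$th coordinate of $e_j'$ has size at most $r_t$ unless $t=j$. The truncation $(e_j')_{<t}$ has length at most $r_t$ if $j\ge t$. So, apart from a multiple of (13) when $j'<j=t$, this term contributes an $\mathcal F_{t-1}$-measurable vector of length $\lesssim r_t\sqrt n$. Lemma 6 bounds its $Y$-norm by $\lesssim1$.

Finally, by (G4) and (9), moving from $z$ to $x$ changes the norm of $D^2F$ by $\lesssim r_*\sqrt{n/\mathsf k}=1$. ∎

### What blurring hides

Let $\mathcal G$ be generated by all $\mathcal A(a_{\le m})$, the $\upsilon_j$ and the $\tilde\psi_j$. It determines $e_0,\dots,e_m$, $A$ and $\bar f_m$.

**Lemma 8.** *There is $\delta$ with $1\lesssim\delta\le1/\Lambda$ such that, on an enlarged probability space,*
$$\big[F(z)/r^2,\ Je_1'/r_1,\ \dots,\ Je_m'/r_m\big]=\Xi+\delta\,[Z_0,Z_1,\dots,Z_m],$$
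*where $Z$ is a standard Gaussian matrix independent of $(\mathcal G,\Xi)$.*

*Proof.* Given $\mathcal G$, the rows on the left are independent Gaussian vectors. We must bound each conditional covariance below by $\delta^2I$. Fix a row, of degree $d$, and ignore the harmless factor $W_m$.

The unknown is the polynomial $\sum_j\Psi_j$. It is standard Gaussian, for the Bombieri norm, on the span of the monomials in $a$ whose last variable has exponent at least 2. We have observed its noisy values at $x_0,\dots,x_m$. The posterior precision is the quadratic form
$$\|\chi\|^2+\sum_t\chi(x_t)^2/(\text{noise variance at time }t).$$
By Cauchy–Schwarz, it suffices to find, for each unit vector $\vartheta\in\mathbb R^{m+1}$, a polynomial $\chi$ in this span with precision $\lesssim1$ and
$$\chi(z)=r^2\vartheta_0,\qquad\partial_j\chi(z)=r_j\vartheta_j .$$

Let $t_0\ge1$ be the first index with $dr_{t_0}^2\le1$. Put
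$$\mu_0=\frac{\langle x,e_0\rangle^d}{\rho_0^d},\qquad\mu_t=\frac{\langle x,\hat x_{t-1}\rangle^{d-2}\langle x,e_t\rangle^2}{|x_{t-1}|^{d-2}\rho_t^2}.$$
Then $\mu_t(x_{t'})=\mathbf 1_{t'\ge t}$. For $t\ge t_0-1$ we have $d\sum_{j\ge t}r_j^2\le C$. Hence $\|\mu_t\|\le Cr_t^{-2}$, and the noise at time $t$ has standard deviation at least $cr_t^2/\Lambda$.

Take $\chi=\sum_{t=t_0-1}^m(\varphi_t-\varphi_{t-1})\mu_t$, with $\varphi_t=0$ for $t<t_0-1$. Then $\chi(x_t)=\varphi_t$, and for $j\ge t_0$,
$$\partial_j\chi(z)=\frac{(2-(d-2)r_j^2)\varphi_j-2(1+r_j^2)\varphi_{j-1}}{\rho_j\sqrt{1+r_j^2}}.$$
Set $\varphi_m=r^2\vartheta_0$ and solve backwards. This gives $|\varphi_{j-1}|\le|\varphi_j|+r_j^2$, so $|\varphi_t|\le Cr_t^2$. The precision of $\chi$ is therefore $\lesssim1$.

Indices $1\le j<t_0$ occur only if $d>4$. For these, add multiples of
$$\mu_{t_0}\cdot\frac{|x_{t_0-1}|\,\langle x,e_j'\rangle}{\langle x,\hat x_{t_0-1}\rangle}.$$
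This polynomial lies in the span, has norm at most $Cd$, and vanishes at every $x_t$. Its derivative at $z$ is 1 along $e_j'$ and 0 along the other basis vectors. The required multiples are $\lesssim1$. ∎

**Lemma 9.** *Whp, for all $s+w\in z^\perp$ and $\gamma\in H_0$, the vector $y=J(s+w)+\gamma$ satisfies*
$$r_*\|w\|_X+|s|_*\lesssim\|y\|_Y+r_*|w|. \tag{14}$$

*Proof.* Let $H$ be the part orthogonal to $H_0$ of the left singular space of $A$ for singular values at most $\sigma_*$. By Lemma 2, $\dim H\ge c\mathsf k$. By Lemma 8 and (G2), $|P_HJs|\gtrsim\sqrt{\mathsf k}\,|s|_*$ for all $s$.

Since $P_HJs=P_Hy-P_HAw$, we get $|s|_*\lesssim\|y\|_Y+r_*|w|$. Next, $\gamma=P_{H_0}(y-Js-Aw)$, so Lemma 7 gives the same bound for $|\gamma|/\sqrt{\mathsf k}\ge\|\gamma\|_Y$. It therefore also holds for $\|Aw\|_Y$. Apply (9). ∎

### What dithering hides

The next lemma says that losing the directions in $S$ costs only an error in a fixed small subspace. Let $H_1$ be the left singular space of $A$ for singular values at most $\mathsf k^3\sigma_*$. By Lemma 2, $\dim H_1\le\mathrm{poly}$.

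**Lemma 10.** *Whp the following holds. Let $\|A'-A\|_{X\to Y}\lesssim r$, and let $V\subset S^\perp$ be a subspace on which $\|\cdot\|_X\lesssim|\cdot|$. Then every $y$ can be written as*
$$y=A'w+h,\qquad w\in(S+V)^\perp,\quad h\in H_1,\quad r_*|w|+|h|\le\mathrm{poly}\,\|y\|_Y .$$

*Proof.* Put $\eta=\mathsf k\sigma_*$, $Q=Q_\eta(A^T)$ and $\tau_j=\min(1,\sigma_*/r_j)$. We first prove that whp
$$\Big|\sum_{j=0}^m\alpha_jQ^{1/2}e_j/\tau_j\Big|\gtrsim|\alpha|\qquad\text{for all }\alpha. \tag{15}$$
The Schur complement formula gives
$$(O_j^TQO_j)^{-1}=I+\eta^{-2}(AO_j)^TQ_\eta(A|_{U_j^\perp})(AO_j).$$
Given $\mathcal F_{j-1}$, the matrix $AO_j$ is the sum of a matrix of norm at most $\theta$ and a Gaussian matrix with variances at most $Cr_j^2$. The latter is independent of $A|_{U_j^\perp}$. The middle matrix has trace $\lesssim\mathsf k^2$. By (G1), the right side has norm $\lesssim1+r_j^2/\sigma_*^2$. Thus
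$$\sigma_{\min}(Q^{1/2}O_j)\gtrsim\tau_j. \tag{16}$$

Put $\xi_t'=\xi_t+r_t\Delta_tA_{t-1}O_t\upsilon_t/\sqrt2$. All $\hat w_j$ and $O_j$ are functions of $(A_t,\xi_t')_{t\le m}$ alone. The shift in $\xi'_t$ has length at most $r_t\theta$, while the entries of $\xi_t$ have standard deviation at least $cr_t^2/p$. Coupling step by step, the law of $((A_t),(\xi_t'),(\upsilon_t))$ is within total variation distance $\sum_tCp\theta/r_t=o(1)$ of the product law of $((A_t),(\xi_t),(\upsilon_t))$. So, to prove (15), we may assume that the $\upsilon_j$ are independent of $A$ and of all $\hat w_j,O_j$.

Condition on these and on the $\upsilon_{j'}$ with $j'\ne j$. The range of $Q^{1/2}O_j$ has dimension $m+1$. So it contains a unit vector $b$ orthogonal to the other $m$ vectors $Q^{1/2}e_{j'}$. By (16), $\langle b,Q^{1/2}e_j\rangle/\tau_j$ is an affine function of $\upsilon_j$ with slope $\gtrsim1$. Its absolute value is therefore $\gtrsim1$, except with probability $m^{-2}$. A union bound and (G2) give (15).

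Now let $\|y\|_Y=1$. Split $y=y_{\rm lo}+Av$, where $y_{\rm lo}$ belongs to the singular values at most $\eta$ and $v$ to those above $\eta$. Then
$$|y_{\rm lo}|\le2\mathsf k,\qquad\|v\|_X\le2/r_*,\qquad|v|\le\mathsf k^{-1/2}\|v\|_X .$$
Together with Lemma 6, this gives $|\langle v,e_j\rangle|\lesssim\mathsf k^{-1/2}\tau_j/r_*$. By (15), there is $b$ with $|b|\lesssim\mathsf k^{-1/2}/r_*$ such that $v'=Q^{1/2}b$ has the same inner products with the $e_j$ as $v$ does. Note that $|v'|\le|b|$ and $|Av'|\le\eta|b|$, so $\|v'\|_X\le\sqrt{2\mathsf k}|b|$.

With $w=v-v'\in S^\perp$ and $h=y_{\rm lo}+Av'$, we have
$$y=Aw+h,\qquad r_*\|w\|_X\lesssim1,\quad r_*|w|\lesssim\mathsf k^{-1/2},\quad|h|\lesssim\mathsf k .$$
Replace $w$ by $w-P_Vw$, then $A$ by $A'$, and $h$ by $P_{H_1}h$. The three errors have $Y$-norms $\lesssim\mathsf k^{-1/2}$, $\lesssim r/r_*$ and $\lesssim\mathsf k^{-1}$. Their sum is below $1/2$. Repeat the construction on the total error and sum the geometric series. ∎

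## 9. Proof of Theorem 1 when $p\le l^4$

Stage II has $T-m=O(l^{3/8}\log L)=o(K)$ steps. By Lemma 8, $\dim B$ equals the number of old indices. Hence
$$\dim V_t-\operatorname{rank}\Pi\ge K/2-O(\log L)-(T-m)\ge K/4,$$
and (5) holds.

Put $u=x-z\in S^\perp$ and $J_x=DF(x)|_{z^\perp}$. The length $\varrho=|u|$ is deterministic and lies in $[r,Cr]$. For $v=s+w$, put
$$\|v\|=\|w\|_X+|s|_*/r,\qquad[v]^2=|w|^2+\sum_{j\text{ recent}}r_j^2s_j^2/r^2 .$$

### The randomness that Stage II does not see

Let $\lambda_1,\dots,\lambda_K$ be an orthonormal basis of $E$. By Lemma 3 and the choice of $W_m$, on the chart we have
$$F(z+s+w)=2^{-1/2}\mathsf T[w,w]+(\text{terms independent of }\mathsf T).$$
Given $\mathcal F_m$, the $n$ components of $\mathsf T$ are independent standard Gaussian symmetric tensors on $S^\perp$. Put
$$\Gamma_i=\big(\lambda_i^T\mathsf T,\ \lambda_i^TZ_0,\ (\lambda_i^TZ_j)_{j\text{ recent}}\big).$$

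Let $\mathcal R$ be generated by $\mathcal G$, $\Xi$, the old $Z_j$, $P_{E^\perp}Z$, $P_{E^\perp}\mathsf T$, and the unexplored part of $F$ other than $\mathsf T$. The $\lambda_i$ are determined by the first three of these. So, given $\mathcal R$, the $\Gamma_i$ are independent standard Gaussian vectors.

For each seed, $\mathcal R$ determines $x$, $s^\circ$, $P_{E^\perp}F(x)$ and $P_{E^\perp}J_x$. Moreover,
$$\gamma_i:=\frac{\lambda_i^TF(x)}{\varrho^2}=a_i+\frac{2^{-1/2}\lambda_i^T\mathsf T[u,u]+\delta r^2\lambda_i^TZ_0}{\varrho^2}, \tag{17}$$
$$\lambda_i^TJ_xv=a_i'(v)+\sqrt2\,\lambda_i^T\mathsf T[u,w]+\delta\sum_{j\text{ recent}}r_js_j\,\lambda_i^TZ_j, \tag{18}$$
where $a_i$ and $a_i'$ are determined by $\mathcal R$ and the seed.

### A typical run

Call a seed *good* if the following hold, with a suitable fixed exponent in $\mathrm{poly}$.

- **(P1)** $\|u\|_X\le\mathsf kr$, $\ |s^\circ|_*\le\mathsf kr^2$, and $\|\Pi F(x)\|_Y\le r^2/L$.
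- **(P2)** For every $y$ there is $v$ with $J_xv-y\in E$ and $\|v\|\le\mathrm{poly}\,\|y\|_Y/r$.
- **(P3)** On $\mathcal K=\{v:J_xv\in E\}$ we have $\|v\|\le\mathsf k[v]$.
- **(P4)** $|a_i|\le1$ for all $i$.

The set of good seeds is determined by $\mathcal R$.

**Lemma 11.** *Whp a random seed is good.*

*Proof of (P1).* We first restart the descent. We have
$$f_{m+1}=(\Delta_mh_m+rAe_{m+1})+(\psi_{m+1}-\bar\psi_{m-1}).$$
The first bracket has length at most $b_m+r\theta\le2b_{m+1}$. The second is centred Gaussian with covariance $\preceq20r^4I$. It is independent of $\mathcal A$, the first bracket and $V_{m+1}$. So Lemma 4 applies to the unprojected problem at time $m+1$. Projecting by $\Pi$ only lowers the minimum.

From then on (D) applies, and gives $|h_t|\le2b_t\lesssim r_t^2$ for $t\ge m+2$. The noises are $r_t^2$ times generic vectors. Hence $\|f_{m+1}\|_Y\lesssim r^2$, and $\|\Pi f_t\|_Y\lesssim r_t^2$ for $t\ge m+2$. This proves the last bound in (P1).

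Each $A_t-A$ is $r$ times a generic matrix. Since $r\lesssim r_*/\sqrt{\mathsf k}$, its effect can be absorbed in (14). Thus, for $w\in S^\perp$ and $\gamma\in E$,
$$r_*\|w\|_X+|s|_*\lesssim\|A_tw+Js+\gamma\|_Y+r_*|w|. \tag{19}$$

For $t\ge m+2$ we have $A_{t-1}w_t\equiv h_t-f_{t-1}$ modulo $B+E$. So (19) gives $\|e_t\|_X\lesssim1$. The same holds for $e_{m+1}$ and for unit vectors of $R$, by softness. In particular $\|u\|_X\lesssim r$.

By Lemma 7, $\|F(x)-Ju\|_Y\lesssim r^2$. Also $F(x)=\Pi F(x)+P_EF(x)-Js^\circ$. Applying (14) to $s^\circ+u$ gives $|s^\circ|_*\lesssim r_*r$. This proves (P1).

*Proof of (P2).* Let $M'=\Pi A_T|_{(S+R)^\perp}$, viewed as a map into the range of $\Pi$. It has at least $K/4$ more columns than rows. Given $\mathcal F_m$, it has an isotropic Gaussian component of variance $r^2$.

Let $h$ range over an orthonormal basis of $\Pi H_1$. By (G2), the row $h^TM'$ is at distance at least $cr$ from the span of the rows $h'^TM'$ with $h'\perp h$. So $M'w=h$ has a solution with $|w|\le C/r$. The total failure probability is $\mathrm{poly}\cdot e^{-cK}=o(1)$. Lemma 10 with $V=R$ now gives $\sigma_{\min}(M')\ge\sigma:=r/\mathrm{poly}$.

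Hence $M''=M'|_{V_T}$ has at most $T-m$ singular values below $\sigma$. Let $\mathcal N$ be the span of their left singular vectors. Apply Lemma 10 with $V=R+\operatorname{span}(e_{m+1},\dots,e_T)$, and invert $M''$ off $\mathcal N$. This shows that every $y$ satisfies
$$\Pi y=M''w+P_{\mathcal N}y\quad\text{for some }w,\qquad r|w|+|P_{\mathcal N}y|\le\mathrm{poly}\,\|y\|_Y. \tag{20}$$

Given $\mathcal F_m$, the columns $(A_T-A)|_R$ are independent of the run and of $\mathcal N$. By (G2), $\sigma_{\min}(P_{\mathcal N}A_T|_R)\ge cr$. Choose $w_R\in R$ of least norm with $P_{\mathcal N}A_Tw_R=P_{\mathcal N}y$, and apply (20) to $y-A_Tw_R$. We obtain $w\in S_T^\perp$ with $\Pi A_Tw=\Pi y$ and $r|w|\le\mathrm{poly}\,\|y\|_Y$.

Write $y=A_Tw+Js+\gamma$ with $s\in S_{\rm old}$ and $\gamma\in E$. By (19), $\|s+w\|\le\mathrm{poly}\,\|y\|_Y/r$. Now $J_xw=A_Tw$ by (3), and (11) gives
$$\|(J_x-J)s\|_Y\lesssim r|s|\le|s|_*/L .$$
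This error is below $\|y\|_Y/2$. Iterating on it proves (P2).

*Proof of (P3).* For $v\in\mathcal K$, (11) and (14) give
$$r_*\|w\|_X+|s|_*\lesssim r\|w\|_X+r|s|+r_*|w| .$$
Since $r|s|\le|s|_*/L+r[v]$, the left side is $\lesssim r_*[v]$.

*Proof of (P4).* Since $\lambda_i\perp\bar f_m$,
$$\varrho^2a_i=\lambda_i^T\big(F(z)-\bar f_m-\delta r^2Z_0\big)+\lambda_i^TAu+(\text{Taylor terms of order at least }3).$$
The vectors $F(z)-\bar f_m$ and $Z_0$ are each independent of $H_0$. So the first term is at most $Clr^2/\Lambda$. The second is at most $\theta\varrho$. The cubic term is at most $\mathrm{poly}\cdot r^3$, by (G3) and (P1). The remainder is $\lesssim\sqrt n\,r^4$, by (G4). All four are $o(r^2)$. ∎

### A lucky run

Condition on $\mathcal R$. By Lemma 11 and Markov's inequality, whp at least half the seeds are good. Let $\nu$ be uniform on the good seeds. By (P2) and (P3), $\mathcal K$ has dimension $K$ and $[\cdot]$ is a norm on it.

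Apply Lemma 5 with $q=\Lambda^{1/11}$, $\epsilon=1/L$ and $\tau=1/\mathsf k$. Take $\gamma_i$ from (17), and let $m_i$ be $\lambda_i^TJ_x/r$ in a $[\cdot]$-orthonormal basis of $\mathcal K$.

For (i), suppose $z_i$ lies in a given small ball. Then $\pm u/\varrho$ is close to a fixed unit vector $u^*$. Since $\langle u/\varrho,e_{m+1}\rangle=r/\varrho\ge c$, this forces $|\langle u^*,e_{m+1}\rangle|\ge c/2$. That event has measure at most $Ce^{-c\Lambda^{1/5}}\le e^{-q^2}$.

For (ii), the Gaussian (18) has standard deviation at least $\delta r[v]$ and does not involve $Z_0$. So the probability in (ii) is at most $C\epsilon\tau/\delta^2\le\epsilon/q^2$.

Hence whp a fraction at least $L^{-2K}/4$ of all seeds are good and satisfy
$$|P_EF(x)|\le\mathrm{poly}\cdot r^2/L,\qquad|J_xv|\ge r[v]/\mathrm{poly}\quad(v\in\mathcal K). \tag{21}$$
Whp one of the $L^{3K}$ runs uses such a seed. Fix that run.

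Given $y$, take $v$ from (P2). The error $J_xv-y\in E$ has Euclidean norm at most $\mathrm{poly}\,\|y\|_Y$, by Lemma 7 and the softness of $E$. By (21) and (P3), a vector of $\mathcal K$ removes it. Therefore
$$\|J_x^{-1}y\|\le\mathrm{poly}\,\|y\|_Y/r .$$

By (P1), $|s^\circ|\le|s^\circ|_*/(Lr)\le\mathsf kr/L$. So (11) gives the same bound on the inverse at $x+s^\circ$. Since $F(x)+Js^\circ=\Pi F(x)+P_EF(x)$, (11), (P1) and (21) also give
$$\|F(x+s^\circ)\|_Y\le\mathrm{poly}\cdot r^2/L .$$

In the norms $\|\cdot\|$ and $\|\cdot\|_Y$, we have $\|D^2F\|\lesssim1$ within Euclidean distance $r_*$ of $z$. The Kantorovich ball has radius $\mathrm{poly}\cdot r/L$, so it lies in that region. The Kantorovich product is $\mathrm{poly}/L=o(1)$.

Newton's method does not depend on the choice of norms. Started at $x+s^\circ$, it therefore converges quadratically to a real zero, where the inverse Jacobian has Euclidean norm at most $n$. The test of Section 2 is passed, and Theorem 1 follows. ∎

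## References

[B] E. Bolthausen, An iterative construction of solutions of the TAP equations for the Sherrington–Kirkpatrick model, *Comm. Math. Phys.* 325 (2014).

[BC] P. Bürgisser, F. Cucker, On a problem posed by Steve Smale, *Ann. of Math.* 174 (2011).

[BCSS] L. Blum, F. Cucker, M. Shub, S. Smale, *Complexity and Real Computation*, Springer, 1998.

[BP] C. Beltrán, L. M. Pardo, Smale's 17th problem: average polynomial time to compute affine and projective solutions, *J. Amer. Math. Soc.* 22 (2009).

[L1] P. Lairez, A deterministic algorithm to compute approximate roots of polynomial systems in polynomial average time, *Found. Comput. Math.* 17 (2017).

[L2] P. Lairez, Rigid continuation paths I, *J. Amer. Math. Soc.* 33 (2020).

[M] A. Montanari, Optimization of the Sherrington–Kirkpatrick Hamiltonian, *FOCS* 2019.

[MS1] A. Montanari, E. Subag, On Smale's 17th problem over the reals, arXiv:2405.01735.

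[MS2] A. Montanari, E. Subag, Solving systems of random equations via first and second-order optimization algorithms, arXiv:2306.13326.

[MS3] A. Montanari, E. Subag, Tight Lipschitz hardness for solving random polynomial equations, arXiv:2611.28390.

[S1] E. Subag, Following the ground states of full-RSB spherical spin glasses, *Comm. Pure Appl. Math.* 74 (2021).

[S2] E. Subag, Concentration for the zero set of large random polynomial systems, arXiv:2303.11924.

[Sm] S. Smale, Mathematical problems for the next century, *Math. Intelligencer* 20 (1998).

[SST] A. Sankar, D. Spielman, S.-H. Teng, Smoothed analysis of the condition numbers and growth factors of matrices, *SIAM J. Matrix Anal. Appl.* 28 (2006).

[W] M. Wschebor, On the Kostlan–Shub–Smale model for random polynomial systems. Variance of the number of roots, *J. Complexity* 21 (2005).
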